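\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\Dpst}{\mathbf{D}_{\mathrm{pst}}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}

\title{Rigidity of de Rham representations in the cohomology of varieties over $p$-adic fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

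\begin{abstract}
De Rham representations of a $p$-adic field $K$ move in analytic families even when their weights and their Frobenius eigenvalues are fixed. We show that the cohomology of varieties often cannot follow these families. Only countably many representations without consecutive Hodge--Tate weights are direct summands of the cohomology of smooth projective $K$-varieties. The main theorem is a similar statement for subrepresentations, in the degree predicted by the weights. For example, if $w\geq 5$, only countably many irreducible isoclinic two dimensional representations with weights $\{0,w\}$ embed in some $H^w(X)$. The proof combines weak admissibility with the Ax--Schanuel theorem for period maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Background.}
Let $K$ be a finite extension of $\Qp$. Extending a theorem of Colmez and Kisin, Nakamura \cite{Na13} proved under mild hypotheses that crystalline points are Zariski dense in the deformation spaces of two dimensional representations of $G_K$. Chenevier \cite{Ch13} and Nakamura \cite{Na14} treated higher dimensions, and B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP23} removed the hypotheses on the residual representation. These theorems reduce questions on arbitrary representations to representations which look like the cohomology of varieties. It is natural to ask which of these actually occur in cohomology.

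The familiar obstruction is that the Frobenius eigenvalues must be Weil numbers (see \S II.5 of \cite{Be04}). It says nothing about the Hodge filtration. A generic two dimensional crystalline representation with given regular weights and given eigenvalues still has $[K:\Qp]-1$ parameters. If the Weil--Deligne representation is irreducible, there are $[K:\Qp]$ parameters. Varieties over $K$ also move in uncountable families, so cardinality gives no obstruction. In weight one the filtration can in fact be moved freely by Serre--Tate theory; see Volkov \cite{Vol05} for a precise result over $\Qp$. This suggests the following local analogue of the Fontaine--Mazur conjecture.

\smallskip
\emph{Let $V$ be an irreducible de Rham representation with weights in $[0,w]$, whose Weil--Deligne representation is Frobenius semisimple and pure of weight $w$, with algebraic integers as eigenvalues. Does $V$ embed in $H^w(X)$ for a smooth projective $X$ over $K$?}
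\smallskip

We show that the answer is negative for every $K$ and every $w\geq5$, and that in many families only countably many members occur.

For direct summands, Griffiths transversality suffices to prove such a statement. For subrepresentations it does not. The submodule of $\Dpst(H^w(X))$ which defines $V$ may move with $X$. Combined with the extension class of $H^w(X)/V$ by $V$, this motion can change the filtration of $V$ in a non-horizontal direction. We exclude this by a global argument.

The use of the Ax--Schanuel theorem \cite{BT19} for $p$-adic period maps comes from Lawrence--Venkatesh \cite{LV20}. The idea that transversality makes intersections atypical comes from Baldi--Klingler--Ullmo \cite{BKU24}. Linear bounds for the dimension of a period image, of the kind in Proposition \ref{classical}(2), were obtained by Khelifa \cite{Kh24}.

\subsection{Overview.}
In \S2, we recall how de Rham representations vary in an algebraic family, and we prove the following theorem.

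\begin{thm}[Theorem \ref{summand}]\label{A}
Up to isomorphism, only countably many representations $V$ of $G_K$ have both of the following properties:
\begin{itemize}
\item[(1)] no two weights of $V$ at the same embedding differ by $1$;
\item[(2)] $V$ is a direct summand of $H^i(X)(m)$ for some $i$, $m$ and some smooth projective $X$ over $K$.
\end{itemize}
\end{thm}

In \S3, we prove the results on complex period maps that we need. In \S4, we prove the main theorem. We call $V$ \emph{large} if $\dim V\geq2$ and the Zariski closure of its image contains $\mathrm{SL}(V)$. A large $V$ is \emph{minimal} if, roughly speaking, it does not descend to a smaller field (Definition \ref{mindef}). We consider the following condition on the weights.
\begin{itemize}
\item[(H)] At every embedding, the smallest weight of $V$ is $0$ and the largest is $w$. Moreover, there are at least four integers $0<j<w$ such that neither $j$ nor $w-j$ is a weight of $V$ at any embedding.
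\end{itemize}

\begin{thm}[\S\ref{end}]\label{B}
Consider the large de Rham representations $V$ of $G_K$ which satisfy \textup{(H)} and one of the following conditions:
\begin{itemize}
\item[(a)] $\WD(V)$ is irreducible;
\item[(b)] $V$ is two dimensional and isoclinic;
\item[(c)] $V$ is minimal, and its largest slope $s$ satisfies $w\dim V\leq [K:\Qp](w-s)$.
\end{itemize}
Up to isomorphism, only countably many of them embed in $H^w(X)$ for a smooth projective $X$ over $K$.
\end{thm}

No assumption is made on $p$, or on the dimension or the reduction of $X$.

\begin{corollary}\label{C}
Let $w\geq5$. Up to isomorphism, only countably many irreducible isoclinic two dimensional representations of $G_K$, with weights $\{0,w\}$ at every embedding, are subrepresentations or quotients of some $H^w(X)$. On the other hand, uncountably many such representations satisfy the hypotheses of the question above. If $K\neq\Qp$, uncountably many of these are crystalline.
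\end{corollary}

The proof compares two numbers. Suppose that $V$ varies in a family of varieties. We reduce to a local system with classical monodromy group, whose period map has some rank $\rho\geq1$. Ax--Schanuel shows that the existence of the subrepresentation imposes at most $\rho-1$ conditions on the Hodge filtration. It also bounds $\rho$ by the Hodge numbers. Weak admissibility then shows that the number of conditions is at least $2\rho-1$.

These results fall short of a description of all representations of geometric origin. Theorem \ref{B} says nothing about $w\leq4$ or about other cohomological degrees. Neither theorem applies to arbitrary subquotients, and we do not claim that countability holds for them.

\subsection*{Notation.}
A $p$-adic field is a finite extension of $\Qp$ in a fixed algebraic closure; there are countably many. The coefficient field $\Omega$ is another algebraic closure of $\Qp$, and we fix an isomorphism $\Omega\simeq\mathbb{C}$. Representations and local systems are defined over finite extensions $E\subset\Omega$ of $\Qp$. We put $\mathcal{P}_K=\Hom_{\Qp}(K,\Omega)$, $d_K=[K:\Qp]$ and $H^i(X)=H^i_{\text{\'et}}(X_{\overline K},\Omega)$.

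For $V$ de Rham and $\sigma\in\mathcal P_K$, let $D_\sigma(V)$ be the $\sigma$-component of $\DdR(V)$, and put $h^j_\sigma(V)=\dim\mathrm{gr}^jD_\sigma(V)$. The \emph{weights} of $V$ at $\sigma$ are the $j$ with $h^j_\sigma(V)\neq0$. Thus $\Qp(-1)$ has weight $1$, which is opposite to the convention of \cite{Na13}.

\section{Families of de Rham representations.}
\subsection{Filtered Weil--Deligne representations.}
The category of $(\varphi,N,G_K)$-modules with coefficients in $\Omega$ is equivalent to that of Weil--Deligne representations \cite[\S4]{BS07}. We fix isomorphisms between its fibre functors $\WD$ and $D_\sigma$. Then $V\mapsto(\WD(V),(F_\sigma)_{\sigma\in\mathcal P_K})$ is an exact and fully faithful tensor functor on de Rham representations.

Let $q=p^f$ be the order of the residue field of $K$. The \emph{slopes} of $V$ are the numbers $v_p(\alpha)/f$, where $\alpha$ runs over the eigenvalues of a geometric Frobenius on $\WD(V)$. We call $V$ \emph{isoclinic} if its slopes are equal. The operator $N$ lowers slopes by $1$. Weak admissibility says that every Weil--Deligne subrepresentation $M\subset\WD(V)$ satisfies
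\begin{equation}\label{wa}
\sum_{\sigma}\sum_j j\dim\mathrm{gr}^j_{F_\sigma}M\ \leq\ d_K\cdot(\text{sum of the slopes of }M),
\end{equation}
with equality for $M=\WD(V)$. Conversely, these conditions characterize the essential image \cite{CF00}.

For a de Rham representation $T$ of $G_K$, we define
\[
\chi(T)=\dim_\Omega(\mathbf B_e\otimes_{\Qp}T)^{G_K}-\dim_\Omega\DdR(T)/F^0,\qquad \mathbf B_e=\mathbf B_{\mathrm{cris}}^{\varphi=1}.
\]
The first term equals $\dim\Hom(1,\WD(T))$.

\begin{lemma}\label{chi}
We have $\chi(T)\leq\dim T^{G_K}$. We have $\chi(T)\leq\chi(T')+\chi(T/T')$ for $T'\subset T$. Moreover, $\chi$ is invariant under induction.
\end{lemma}
\begin{proof}
The space $T^{G_K}$ is the kernel of $(\mathbf B_e\otimes T)^{G_K}\to\DdR(T)/F^0$. The source is left exact in $T$ and the target is exact. Both are invariant under induction by Shapiro's lemma.
\end{proof}

\subsection{$p$-adic period maps.}
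Let $S$ be a smooth variety over $K$. There is an exact tensor functor $\DdR$ from de Rham local systems on $S$ to algebraic vector bundles with a regular connection and a Griffiths transversal filtration \cite[Theorem 1.1]{DLLZ23}. It is compatible with restriction to points. For $f$ smooth and projective, it sends $R^if_*\Qp$ to the Gauss--Manin connection with its Hodge filtration.

\begin{thm}[Shimizu]\label{shimizu}
Let $\LL$ be a de Rham local system on $S$, and let $s_0\in S(K)$. There are an open neighborhood $B\subset S(K)$ of $s_0$ and isomorphisms of $(\varphi,N,G_K)$-modules $\Dpst(\LL_s)\simeq\Dpst(\LL_{s_0})$, for $s\in B$, which induce parallel transport on $\DdR$.
\end{thm}
\begin{proof}
Choose a spherical polyannulus $U$ containing $s_0$, inside a polydisc on which the connection has a horizontal basis. Then $\LL|_U$ is horizontal de Rham. By the main theorem of \cite{Sh22}, it becomes horizontal semistable over a finite Galois extension $L/K$. The associated module $\mathbf D^\nabla_{\mathrm{st}}$ is a $(\varphi,N,\mathrm{Gal}(L/K))$-module, whose de Rham module is the space of horizontal sections on $U$. Specialization at $s\in B:=U(K)$ identifies it with $\mathbf D_{\mathrm{st}}(\LL_s|_{G_L})$.
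\end{proof}

Thus, on $B$, the representation $\LL_s$ is given by a fixed $(\varphi,N,G_K)$-module with a filtration $F(s)$. The map $s\mapsto F(s)$ is analytic, and its derivative lies in $F^{-1}\End/F^0\End$.

We will use two elementary countability facts.

First, every smooth projective variety over $K$ is the fibre at a $K$-point of a smooth projective family with smooth base, defined over $\mathbb Q$. There are countably many such families. By Theorem \ref{shimizu}, the Frobenius eigenvalues of all $\WD(H^i(X))$ therefore lie in a countable algebraically closed field $\Omega_0\subset\Omega$.

Second, a locally closed analytic subset of a second countable $\Qp$-manifold is a countable union of \emph{polydiscs}, that is, of images of maps from $\mathbb Z_p^r$ $(r\geq0)$ given by convergent power series. This follows by noetherian induction on the singular loci of reduced affinoids. After subdividing, any given analytic map is also given by convergent power series on each polydisc.

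\subsection{Direct summands.}
\begin{thm}\label{summand}
Theorem \ref{A} holds. Moreover, let $E$ contain all the $\sigma(K)$, and let $\mathcal D_0$ be a $(\varphi,N,G_K)$-module over $E$. Let $\mathrm{Fl}$ be its variety of filtrations with given weights $(k_{a,\sigma})$. Assume that
\[
\#\{(a,b,\sigma): k_{a,\sigma}-k_{b,\sigma}\geq2\}\ \geq\ \dim_E\End(\mathcal D_0).
\]
Then the filtrations which define a direct summand of some $H^i(X)(m)$ form a set of measure zero in $\mathrm{Fl}(E)$.
\end{thm}
\begin{proof}
We may fix the family, the integers $i$ and $m$, the field $E$, and a neighborhood $B$ as in Theorem \ref{shimizu}. By Krull--Schmidt, being a direct summand can be tested over $E$. Let $\mathcal D$ be the constant $(\varphi,N,G_K)$-module, and put $\mathcal E=\End(\mathcal D)$. This finite dimensional algebra has finitely many conjugacy classes of idempotents, so we may fix an idempotent $e$.

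The corresponding summands are given by the points of the $\Qp$-analytic set
\[
\Sigma=\{(s,g)\in B\times\mathcal E^\times : e\text{ preserves }g^{-1}F(s)\}.
\]
Let $\psi(s,g)$ be the filtration induced by $g^{-1}F(s)$ on $\mathcal D_0:=e\mathcal D$. Its type is locally constant, so we may assume that $\psi$ takes values in one $\mathrm{Fl}(E)$.

Along an analytic arc in $\Sigma$, the derivative of $g^{-1}F(s)$ is the class of $\theta-u$, with $\theta\in F^{-1}\End$ and $u=g^{-1}g'\in\mathcal E$. Since $e$ preserves the filtration, the derivative of $\psi$ is the class of
\begin{equation}\label{der}
e\theta e-eue\ \in\ \bigoplus_\sigma F^{-1}\End(D_\sigma(\mathcal D_0))+\End(\mathcal D_0).
\end{equation}
Scalars act trivially on $\mathrm{Fl}$. Under the numerical assumption, \eqref{der} therefore shows that $\psi$ has nowhere surjective derivative on any polydisc in $\Sigma$. Its image has measure zero by Sard's theorem.

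Now suppose that no two weights differ by $1$. Then $F^{-1}=F^0$ in \eqref{der}, so $\psi$ is tangent to the orbits of the algebraic group $\mathrm{Aut}(\mathcal D_0)$. By Rosenlicht's theorem, $\mathrm{Fl}$ is a finite union of invariant locally closed subsets which have geometric quotients. Cover their preimages in $\Sigma$ by countably many polydiscs. On each polydisc, the map to the quotient has zero derivative, and hence is constant. So $\psi(\Sigma)$ meets only countably many geometric orbits.
\end{proof}

\subsection{Monodromy groups.}
Let $S$ be smooth and connected over $\Qp$, with a rational point $s_0$. Let $f:\mathcal X\to S$ be smooth and projective, and put $\HH=R^wf_*\Qp$. Assume that the Zariski closure $G$ of the geometric monodromy is connected. It is semisimple \cite[4.2.9]{De71}, and $\mathrm{Lie}\,G$ is a local subsystem of $\End(\HH)$.

\begin{lemma}\label{mono}
The space $\DdR(\mathrm{Lie}\,G)_{s_0}\otimes\mathbb C$ is the Lie algebra of the algebraic monodromy group of the Gauss--Manin connection on $S(\mathbb C)$.
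\end{lemma}
\begin{proof}
Consider the Tannakian category generated by $\HH$, with the fibre functor $\DdR(-)_{s_0}$. Let $G'$ be the subgroup of its Tannakian group which acts trivially on all geometrically constant objects. Then $G'$ is a form of $G$, with Lie algebra $\DdR(\mathrm{Lie}\,G)_{s_0}$. Geometrically constant objects have trivial connections, so $G'$ contains the differential Galois group. By regularity, the latter is the algebraic monodromy group over $\mathbb C$. It has dimension $\dim G$ by the comparison of \'etale and Betti cohomology. Hence it equals $G'$.
\end{proof}

\section{Complex period maps.}
In this section, $S$ is a smooth connected quasi-projective complex variety with a polarizable integral variation of Hodge structure. Let $G$ be the identity component of its complex algebraic monodromy group. On a small ball $\Delta\subset S$, the period map takes values in a single $G$-orbit $\check D$ of filtrations. This orbit is the product of flag varieties $\check D_{\g}$, where $\g$ runs over the simple ideals of $\mathrm{Lie}\,G$. We denote the components of the period map by $\Phi_\g$.

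\subsection{The Ax--Schanuel theorem.}
We use the following consequence of \cite[Theorem 1.1]{BT19}.

\begin{thm}[Bakker--Tsimerman]\label{BT}
Let $Z\subset\check D$ be a closed algebraic subset. Let $U\subset\Delta$ be an irreducible analytic subset which the period map sends into $Z$. If $U$ is Zariski dense in $S$, then $\codim Z\leq\codim U$.
\end{thm}

By taking preimages, the same holds with $\check D$ replaced by a product of some of its factors.

\begin{lemma}\label{upper}
Let $\Phi$ be a product of some of the $\Phi_\g$, and let $\rho$ be its generic rank. Let $U\subset\Delta$ be an irreducible analytic subset which is Zariski dense in $S$, and on which $\Phi$ is not constant. If a closed algebraic subset $Z$ contains $\Phi(U)$, then $\codim Z\leq\rho-1$.
\end{lemma}
\begin{proof}
Choose $x\in U$ such that every component of $\Phi^{-1}(Z)$ through $x$ contains $U$. By semicontinuity, the fibre of $\Phi$ has a component through $x$ of codimension at most $\rho$. It lies in a component $U'\supset U$ of $\Phi^{-1}(Z)$. As $\Phi$ is not constant on $U'$, we have $\codim U'\leq\rho-1$. Apply Theorem \ref{BT} to $U'$.
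\end{proof}

\subsection{The rank of the period map.}
Fix a simple ideal $\g$. Its Hodge filtration at a base point is split by a semisimple element $\mu\in\g$. Let $H$ be a nontrivial irreducible representation of $\g$. We filter $H$ by the eigenvalues of $\mu+c$, where the constant $c$ makes the smallest eigenvalue $0$. Let $w$ be the largest eigenvalue, and put $h^j=\dim\mathrm{gr}^jH$.

\begin{prop}\label{classical}
Assume that $w\geq5$ and $\mathrm{gr}^w\g\neq0$.
\begin{itemize}
\item[(1)] $\g$ is $\mathfrak{sl}(H)$, $\mathfrak{sp}(H)$ or $\mathfrak{so}(H)$, and it is not $\mathfrak{so}_8$.
\item[(2)] The generic rank of $\Phi_\g$ is at most $h^j$, for every $0<j<w$.
\end{itemize}
\end{prop}
\begin{proof}
(1) Choose simple roots so that $\mu=\sum\mu_i\varpi_i^\vee$ with $\mu_i\in\mathbb Z_{\geq0}$. Suppose that some $\mu_i\geq2$. Then $F^{-1}\g$ lies in the $i$-th maximal parabolic subalgebra. By transversality, the projection of $\Phi_\g$ to the corresponding flag variety is constant. This contradicts Theorem \ref{BT} for $U=\Delta$. Hence $\mu_i\in\{0,1\}$.

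Let $\theta=\sum\theta_i\alpha_i$ be the highest root and $\lambda$ the highest weight of $H$. Put $r_i(\lambda)=\langle\lambda-w_0\lambda,\varpi_i^\vee\rangle$, where $w_0$ is the longest Weyl element. The root vector of $\theta$ acts nontrivially on $H$, so $r_i(\lambda)\geq\theta_i$. By assumption,
\[
\sum\mu_i r_i(\lambda)=w\leq\sum\mu_i\theta_i .
\]
Hence $\mu$ is supported on $I=\{i:r_i(\lambda)=\theta_i\}$, and $w\leq\sum_{i\in I}\theta_i$. Since $r_i$ is additive in $\lambda$ and $I$ is nonempty, $\lambda$ is fundamental.

We read off $I$ from Bourbaki's tables. Apart from the standard representations and their images under diagram automorphisms, $I$ is nonempty only in the following cases.
\[
\begin{array}{l|c|c}
(\g,H)& I&\sum_{i\in I}\theta_i\\ \hline
A_n,\ \varpi_j\ (1<j<n)&\{1,n\}&2\\
C_n,\ \varpi_j\ (j\geq2)&\{1\}&2\\
B_n\ (n\geq3),\ D_n\ (n\geq5),\ \text{(half) spin}&\{1,2\}&3\\
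G_2,\ E_6,\ \dim H=7,\ 27&\{2\}&2\\
F_4,\ E_7,\ \dim H=26,\ 56&\{1\}&2
\end{array}
\]
For the eight dimensional representations of $D_4$, the sum is $4$. Since $w\geq5$, this proves (1).

(2) Choose a Hodge generic point $s\in\Delta$ at which $\Phi_\g$ has maximal rank, and a nonzero vector $v\in F^{j+1}(s)H$. Put $Z_v=\{F\in\check D_\g:v\in F^{j+1}H\}$.

The orbit of $v$ has dimension $\dim H-\epsilon$, where $\epsilon=1$ in the orthogonal case and $\epsilon=0$ otherwise. Consider the pairs $(F,v')$ with $v'\in F^{j+1}H$ in this orbit. Counting their dimension in two ways gives
\[
\codim Z_v\geq h^0+\dots+h^j-\epsilon .
\]
In the orthogonal case $\mathrm{gr}^w\g\simeq\wedge^2\mathrm{gr}^wH$ is nonzero, so $h^0=h^w\geq2$. In all cases, therefore, $\codim Z_v>h^j$.

On the other hand, the germ of $\Phi_\g^{-1}(Z_v)$ at $s$ is the zero set of $h^j$ functions (compare \cite[\S5.3]{Voi03}). Indeed, split $H/F^{j+1}\simeq\mathrm{gr}^jH\oplus H/F^j$ holomorphically, and write $v=(v_1,v_0)$. Since $v$ is flat, transversality gives $dv_0=Av_0+A'v_1$ for matrices $A,A'$ of holomorphic forms. So $v_0$ vanishes on every analytic arc through $s$ in $\{v_1=0\}$.

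Let $U$ be a component of $\Phi_\g^{-1}(Z_v)$ through $s$, so that $\codim U\leq h^j$. Let $Y$ be the smooth locus of the Zariski closure of $U$. It contains Hodge generic points of $S$. By \cite[Theorem 1]{An92}, the connected monodromy group $G_Y$ of $Y$ is normal in the generic Mumford--Tate group, and hence in $G$. If $\g\subset\mathrm{Lie}\,G_Y$, then Theorem \ref{BT} on $Y$ gives $\codim Z_v\leq h^j$, a contradiction. So $G_Y$ acts trivially on $\check D_\g$, and $\Phi_\g$ is constant on $U$. Hence its rank at $s$ is at most $\codim U\leq h^j$.
\end{proof}

\section{Rigidity of subrepresentations.}
\subsection{Minimal representations and an estimate.}
In this section, $I$ denotes a sufficiently small open subgroup of the inertia group of $\Qp$, normal in $G_{\Qp}$. If $V$ is large, then the Zariski closure of the image of $I$ still contains $\mathrm{SL}(V)$, because the quotient of $G_K$ by inertia is abelian.

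\begin{defn}\label{mindef}
A large representation $V$ of $G_K$ is \emph{minimal} if every $g\in G_{\Qp}$ such that $V^g|_I\simeq V|_I$ for some $I$ belongs to $G_K$.
\end{defn}

\begin{lemma}\label{model}
Let $V$ be a large de Rham representation of $G_K$. There are a subfield $K'\subset K$ and a minimal de Rham representation $V'$ of $G_{K'}$ such that $V'|_{G_K}\simeq V\otimes\eta$, where the character $\eta$ is finite on inertia.
\end{lemma}
\begin{proof}
The elements $g$ in Definition \ref{mindef} form an open subgroup $G_{K'}\supset G_K$. By Schur's lemma, the projectivization of $V$ extends to $G_{K'}$. By Tate's theorem (see \cite{Pa19}), this extension lifts to a representation $V'$, and $V'|_{G_K}\simeq V\otimes\eta$ for some character $\eta$. The $G_{K'}$-conjugates of $\eta$ agree on some $I$. So the Sen weight of $\eta$ at $\sigma$ depends only on $\sigma|_{K'}$. After twisting $V'$ by a character of $G_{K'}$, these weights are zero. Then $\eta$ is finite on inertia, and $V'$ is de Rham and minimal.
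\end{proof}

Let $s(V)$ be the largest slope of $V$. We will use the conditions (a), (b), (c) through the following property.
\begin{itemize}
\item[(N)] For every Weil--Deligne representation $M$,
\[
\dim\Hom(\WD(V),M)\leq d_K\,(1-s(V)/w)\dim M .
\]
\end{itemize}

\begin{lemma}\label{estimate}
Let $V$ satisfy \textup{(H)} and \textup{(N)}. Let $Q$ be a de Rham representation of $G_K$ with weights in $[0,w]$. Then
\[
-\chi(V^\vee\otimes Q)\ \geq\ \sum_{\sigma\in\mathcal P_K}\ \sum_{0<j<w}\frac jw\,h^j_\sigma(Q).
\]
\end{lemma}
\begin{proof}
Let $M\subset\WD(Q)$ be the part of slope at most $s(V)$, and put $m=\dim M$. It is stable under $N$, and it contains the image of every morphism from $\WD(V)$. Since $\dim\mathrm{gr}^j_{F_\sigma}M\leq h^j_\sigma(Q)$, the inequality \eqref{wa} gives
\[
d_Kmw-\sum_\sigma\sum_{j<w}(w-j)h^j_\sigma(Q)\leq d_Km\,s(V).
\]
By (N), it follows that $\dim\Hom(\WD(V),\WD(Q))\leq\sum_\sigma\sum_{j<w}(1-j/w)h^j_\sigma(Q)$. Since $w$ is a weight of $V$ at every embedding, we also have
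\[
\dim\DdR(V^\vee\otimes Q)/F^0\geq\sum_\sigma\sum_{j<w}h^j_\sigma(Q).
\]
The lemma follows by subtraction.
\end{proof}

\subsection{Reduction to a classical group.}\label{red}
Fix $K$ and $w$. Let $\mathcal V$ be the set of minimal de Rham representations of $G_K$ which satisfy (H) and (N). The \emph{class} of $V\in\mathcal V$ is the isomorphism class of its projectivization. By Schur's lemma, it is determined by the restriction to any $I$.

Let $T$ be a representation of the Galois group of any $p$-adic field. We say that $V$ \emph{occurs} in $T$ if $\Hom_I(V,T)\neq0$ for some $I$. We say that $T$ \emph{carries} $V$ if some $I$ acts on $\mathbb P(V)$ through an algebraic quotient of the Zariski closure of its image in $\mathrm{GL}(T)$. If $V$ occurs in $T$, then $T$ carries $V$. A connected algebraic group has finitely many simple adjoint quotients, so a given $T$ carries finitely many classes.

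\begin{prop}\label{main}
Let $f:\mathcal X\to S$ be a smooth projective morphism of varieties over $\Qp$, and put $\HH=R^wf_*\Omega$. Only countably many classes of $V\in\mathcal V$ occur in the representations $\HH_s$, for $s\in S(\Qp)$.
\end{prop}

The proof occupies this subsection and the next. Suppose that the proposition is false, and take a counterexample with $\dim S$ as small as possible. We may assume that $S$ is smooth, affine and connected. It is geometrically connected, as it has a rational point. By minimality:
\begin{equation}\label{dense}
\text{a subset of $S(\Qp)$ on which uncountably many classes occur is Zariski dense.}
\end{equation}

There are finitely many homomorphisms from $G_{\Qp}$ to a given finite group. So, for each $m$, the set $S(\Qp)$ is covered by the rational points of finitely many finite \'etale covers of $S$, on which the monodromy is geometrically trivial modulo $p^m$. We replace $S$ by a suitable component of one of them, with $m$ large. Then the algebraic geometric monodromy group $G$ is connected. Moreover, the geometric monodromy lifts to the simply connected cover $\widetilde G$, equivariantly for the conjugation action of $\pi_1(S)$. Indeed, $\widetilde G\to G$ is a local isomorphism of $p$-adic Lie groups, and $\pi_1(S)$ is compact.

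Let $\lambda$ be an irreducible representation of a simple factor of $\widetilde G_\Omega$. It defines an irreducible local system on $S_{\overline{\mathbb Q}_p}$. The group $G_{\Qp}$ permutes the isomorphism classes of the $\lambda$ through a finite quotient. Let $G_{K_\lambda}$ be the stabilizer of $\lambda$. By Schur's lemma, the local system extends projectively to $S_{K_\lambda}$. A rational point splits $\pi_1(S_{K_\lambda})\to G_{K_\lambda}$, so Tate's theorem gives a linear extension $\LL_\lambda$.

By the main theorem of \cite{Pe23}, a geometrically irreducible local system on a smooth variety over a $p$-adic field becomes de Rham after a twist by a character of the Galois group of the field. So we may assume that $\LL_\lambda$ is de Rham. Twisting by conjugates of a Lubin--Tate character, we also arrange that its smallest weight is $0$ at every embedding.

\begin{lemma}\label{onefactor}
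There is a nontrivial $\lambda$ with the following properties, where $\LL=\LL_\lambda$ and $\g$ is the Lie algebra of the corresponding simple factor.
\begin{itemize}
\item[(1)] Uncountably many classes occur in both $\HH_s$ and $\LL_s$ for some $s\in S(\Qp)$.
\item[(2)] At every embedding, the largest weight of $\LL$ is $w$, and $w$ is a weight of $\g$.
\end{itemize}
\end{lemma}
\begin{proof}
Over a finite extension $L$ of $\Qp$, the local system $\HH$ is a finite direct sum of local systems
\[
\LL_{\lambda_1}\otimes\dots\otimes\LL_{\lambda_r}\otimes M .
\]
Here the $\lambda_i$ are nontrivial representations of distinct simple factors, and the multiplicity space $M$ is a de Rham representation of $G_L$. If $V$ occurs in $\HH_s$, it occurs in one of these summands.

Then one of the tensor factors carries $V$. To see this, let $\mathfrak h$ be the Lie algebra of the Zariski closure of $I$, acting on the direct sum of the factors. It surjects onto $\mathfrak{pgl}(V)$. The kernels of its actions on the factors are ideals with zero intersection, so their iterated bracket is zero. Since $\mathfrak{pgl}(V)$ is simple, one of these ideals maps to zero.

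The representations $M$ carry finitely many classes. So there is one summand, and one of its factors $\LL=\LL_{\lambda_i}$, which accounts for uncountably many classes. Let $V$ and $s$ belong to one of them. The image of $I$ in $\mathrm{GL}(\LL_s)$ normalizes $\g$, so its Lie algebra lies in $\g\oplus\Omega$. Hence $\g_s$ carries $V$, and $\mathfrak{pgl}(V)|_I$ is a subquotient of $\g_s|_I$.

By (H), $w$ is then a weight of $\g\subset\End(\LL)$ at every embedding. So the largest weight of $\LL$ is at least $w$. The whole tensor product has weights in $[0,w]$. Therefore the largest weight of $\LL$ is $w$, and all the weights of the other factors are $0$. By Sen's theorem, some $I$ acts trivially on the other factors. Hence $V$ occurs in $\LL_s$.
\end{proof}

Let $G_{K_1}$ be the stabilizer of the ideal $\g$, and put $K_2=K_\lambda\supset K_1$. Thus $\g$ is a local system on $S_{K_1}$, and $\LL$ is a local system on $S_{K_2}$. By Lemma \ref{mono}, the $D_\tau(\g)$ for $\tau\in\mathcal P_{K_1}$ are distinct simple ideals of the complex monodromy algebra. Let $\Phi=(\Phi_\tau)_\tau$ be the corresponding part of the complex period map, and let $\rho$ be its generic rank.

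Condition (H) implies that $w\geq5$. So Proposition \ref{classical} applies to the action of $D_\tau(\g)$ on $D_\sigma(\LL)$, for any $\sigma\in\mathcal P_{K_2}$ above $\tau$. Summing its second part over $\tau$, we obtain
\begin{equation}\label{rank}
\rho\leq\sum_{\sigma\in\mathcal P_{K_2}}h^j_\sigma(\LL)\qquad(0<j<w).
\end{equation}
By its first part, we are in one of the following three cases:
\begin{itemize}
\item[(i)] $\g=\mathfrak{sl}(\LL)$ and $K_2=K_1$;
\item[(ii)] $\g=\mathfrak{sp}(\LL)$ or $\mathfrak{so}(\LL)$, and $K_2=K_1$;
\item[(iii)] $\g=\mathfrak{sl}(\LL)$, $[K_2:K_1]=2$, and an element $c\in G_{K_1}\setminus G_{K_2}$ sends $\lambda$ to its dual.
\end{itemize}
Put $c=1$ in case (ii). In cases (ii) and (iii), Schur's lemma gives a perfect pairing $\LL\otimes\LL^c\to\nu$, where $\nu$ is a character of $G_{K_2}$. Both $\LL$ and $\LL^c$ have extreme weights $0$ and $w$, so $\nu$ has weight $w$ at every embedding.

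\subsection{The number of conditions.}
We call $s\in S(\Qp)$ \emph{special} if some $V\in\mathcal V$ occurs in $\LL_s$.

\begin{lemma}\label{subalg}
If $s$ is special, there is a $G_{K_1}$-stable subalgebra $\p_s\subset\g_s$ such that
\[
-\chi(\g_s/\p_s)\geq2\rho-1 .
\]
It is either parabolic or the fixed algebra of an involution.
\end{lemma}
\begin{proof}
Let $V$ occur in $\LL_s$. Choose an irreducible $G_{K_2}$-subrepresentation $W$ of the $G_{K_2}$-span of a copy of $V|_I$. Then $W|_I$ is a sum of conjugates of $V|_I$, and it contains $V|_I$. By minimality, the stabilizer of $V|_I$ in $G_{K_2}$ is $G_{K_3}$, where $K_3=KK_2$. Clifford theory gives
\[
W\simeq\Ind_{G_{K_3}}^{G_{K_2}}(V\otimes A),\qquad A=\Hom_I(V,W).
\]
All the weights of $A$ are $0$.

In case (i), put $W^\perp=\LL_s$. In the other cases, let $W^\perp\subset\LL_s$ be the annihilator of $W^c$. Since $W$ is irreducible, either $W\subset W^\perp$ or $\LL_s=W\oplus W^\perp$. Let $\p_s$ be the common stabilizer of $W$ and $W^\perp$ in $\g_s$. Accordingly, it is parabolic or the fixed algebra of an involution. It is stable under $G_{K_1}$, because in case (iii) the element $c$ exchanges the stabilizers of $W$ and $W^\perp$.

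Put $Q=(W+W^\perp)/W$. There is an exact sequence
\begin{equation}\label{seq}
0\to\Ind_{G_{K_2}}^{G_{K_1}}\Hom(W,Q)\to\g_s/\p_s\to\m\to0,
\end{equation}
where $\m|_{G_{K_2}}$ embeds in $\Hom(W,\LL_s/(W+W^\perp))$. In cases (i) and (ii), this holds because $\g_s/\p_s$ is a subspace of $\Hom(W,\LL_s/W)$ which contains $\Hom(W,Q)$. In case (iii), the stabilizer of $W^\perp$ modulo $\p_s$ is $\Hom(W,Q)$, and the first term of \eqref{seq} is the direct sum of this space and its image under $c$.

The representation $W$ is irreducible, and $\dim\LL_s/(W+W^\perp)\leq\dim W$. So $\chi(\m)\leq\dim\m^{G_{K_1}}\leq1$ by Lemma \ref{chi}.

By invariance under induction, the first term of \eqref{seq} has the same $\chi$ as the $G_K$-representation
\[
V^\vee\otimes Q',\qquad Q'=\Ind_{G_{K_3}}^{G_K}(A^\vee\otimes Q).
\]
Let $J$ be the set of all the integers $j$ as in (H). It is stable under $j\mapsto w-j$, so $\sum_{j\in J}j/w=\#J/2\geq2$. No element of $J$ is a weight of $W$. The same is true of $\LL_s/W^\perp$, which is either $0$ or $(W^c)^\vee\otimes\nu$. Hence $h^j_\sigma(Q)=h^j_\sigma(\LL)$ for $j\in J$. By \eqref{rank},
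\[
\sum_{\sigma\in\mathcal P_K}h^j_\sigma(Q')\geq\sum_{\sigma\in\mathcal P_{K_2}}h^j_\sigma(Q)\geq\rho\qquad(j\in J).
\]
Lemma \ref{estimate} now gives $-\chi(V^\vee\otimes Q')\geq2\rho$. We conclude by applying Lemma \ref{chi} to \eqref{seq}.
\end{proof}

Cover $S(\Qp)$ by countably many open sets on which Theorem \ref{shimizu} applies to $\g$. Choose one of them, $B$, which accounts for uncountably many of the classes in Lemma \ref{onefactor}(1).

On $B$, the Weil--Deligne representation $\WD(\g_s)$ is a constant simple Lie algebra $\g_0$. Let $G_0$ be its adjoint group. The filtrations $F_\tau(s)$ are points of flag varieties $\check D_\tau$ of $G_0$. They define a $p$-adic analytic map
\[
\Phi_p:B\to\prod_{\tau\in\mathcal P_{K_1}}\check D_\tau .
\]
At every point of $B$, the maps $\Phi_p$ and $\Phi$ have the same Taylor series, under the identifications $\g_0\simeq D_\tau(\g_s)$. Indeed, both are computed from the formal horizontal sections of the same algebraic connection.

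\begin{lemma}\label{Z}
There is a closed algebraic subset $Z\subset\prod_\tau\check D_\tau$ with $\codim Z\geq2\rho-1$, which contains $\Phi_p(s)$ for every special $s\in B$.
\end{lemma}
\begin{proof}
Let $s$ be special, and put $\p=\WD(\p_s)\subset\g_0$. The normalizer $P\subset G_0$ of $\p$ has Lie algebra $\p$. Let $Y\subset G_0/P$ be the variety of those conjugates of $\p$ which are Weil--Deligne subrepresentations, and let $Y'$ be a component of $Y$ through $\p$. The tangent space of $Y$ at $\p$ consists of Weil--Deligne invariants of $\g_0/\p$. So
\[
\dim Y'\leq\dim\Hom(1,\WD(\g_s/\p_s)).
\]

Let $O_\tau$ be the $G_0$-orbit of $(\p,F_\tau(s))$ in $G_0/P\times\check D_\tau$. The fibres of $O_\tau\to G_0/P$ have codimension
\[
\dim\g_0/(\p+F^0_\tau(s))=\dim D_\tau(\g_s/\p_s)/F^0
\]
in $\check D_\tau$. Let $Z_s$ be the closure of the set of $(F_\tau)_\tau$ for which some $y\in Y'$ satisfies $(y,F_\tau)\in O_\tau$ for all $\tau$. Then $\Phi_p(s)\in Z_s$, and
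\[
\codim Z_s\geq\sum_\tau\dim D_\tau(\g_s/\p_s)/F^0-\dim Y'\geq-\chi(\g_s/\p_s)\geq2\rho-1 .
\]

It remains to see that there are finitely many different $Z_s$. There are finitely many conjugacy classes of $\p$, and each $Y$ has finitely many components. Moreover, $G_0$ has finitely many orbits on $G_0/P\times\check D_\tau$. This is the Bruhat decomposition in the parabolic case, and it is proved in \cite{Sp85} for the fixed group of an involution. We let $Z$ be the union of the $Z_s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The analytic set $\Phi_p^{-1}(Z)$ is a countable union of polydiscs. One of them, $\gamma:\mathbb Z_p^r\to B$, accounts for uncountably many of the classes in Lemma \ref{onefactor}(1). Its image is Zariski dense by \eqref{dense}. The map $\Phi_p\circ\gamma$ is not constant. Otherwise all the $\g_{\gamma(u)}$ would be isomorphic, and they would carry only finitely many classes.

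Substituting the power series $\gamma$ defines a homomorphism from the ring of germs of holomorphic functions at $\gamma(0)\in S(\mathbb C)$ to $\mathbb C[[u_1,\dots,u_r]]$. Its kernel is prime, so it is the ideal of an irreducible analytic germ $U$. The kernel contains no nonzero regular function on $S_{\mathbb C}$, so $U$ is Zariski dense. Since $\Phi$ and $\Phi_p$ have the same Taylor series, $\Phi$ maps $U$ into $Z$ and is not constant on $U$. In particular $\rho\geq1$. Lemma \ref{upper} and Lemma \ref{Z} now give
\[
2\rho-1\leq\codim Z\leq\rho-1,
\]
which is a contradiction.
\end{proof}

\subsection{Proofs of the main results.}\label{end}
\begin{proof}[Proof of Theorem \ref{B}]
Let $V\subset H^w(X)$ be as in the theorem. The character $\det V$ is de Rham, with Frobenius eigenvalue in $\Omega_0$, so it belongs to a countable set. The determinant and the projectivization determine $V$ up to finitely many possibilities. It therefore suffices to show that there are countably many projectivizations.

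Take $(K',V')$ as in Lemma \ref{model}. Then $V'$ satisfies (H). Regard $X$ as a smooth projective scheme over $\Qp$. It is the fibre at a rational point $s$ of one of countably many families, and $V'$ occurs in the corresponding $\HH_s=\Ind_{G_K}^{G_{\Qp}}H^w(X)$. By Proposition \ref{main} for the field $K'$, the $V'$ which satisfy (N) give countably many projectivizations. We check (N) in each case.

In case (c), we have $K'=K$, and (N) follows from the trivial bound
\[
\dim\Hom(\WD(V'),M)\leq\dim V\cdot\dim M .
\]

In case (a), put $n=\dim V$. The representation $\WD(V')$ is irreducible, so $\dim\Hom(\WD(V'),M)\leq\dim M/n$, and $V'$ is isoclinic. The equality in \eqref{wa} gives
\[
nd_{K'}(w-s(V'))=\sum_{\sigma,j}(w-j)h^j_\sigma(V')\geq w,
\]
because $0$ is a weight. So (N) holds.

In case (b), we have $s(V')=w/2$ and $N=0$. Put $e=\dim\End(\WD(V'))$. The representation $\WD(V')$ is irreducible ($e=1$), or reducible and generated by one vector ($e=2$), or scalar ($e=4$). In each case $\dim\Hom(\WD(V'),M)\leq\frac e2\dim M$. So (N) holds if $e\leq d_{K'}$.

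Suppose instead that $e>d_{K'}$. Since $V'$ is irreducible, the stabilizer of its filtration in $\mathrm{Aut}(\WD(V'))$ consists of scalars. The orbit of the filtration has dimension $e-1\geq d_{K'}$, so it is the unique open orbit in $(\mathbb P^1)^{d_{K'}}$. Thus $V'$ is determined by $\WD(V')$. As $e\geq2$, the latter is, up to twist, either a unipotent Jordan block or $1\oplus\eta$, where $\eta$ has Frobenius eigenvalue in $\Omega_0$. Twists which preserve the slopes come from Galois characters of weight $0$. So these $V'$ also give countably many projectivizations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By hard Lefschetz and Poincar\'e duality, $H^w(X)^\vee(-w)\simeq H^w(X)$. The conditions on $V$ are preserved by $V\mapsto V^\vee(-w)$, so it suffices to treat subrepresentations. Condition (H) holds because $w\geq5$. So the large $V$ are covered by Theorem \ref{B}(b).

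If $V$ is irreducible and not large, then $V|_{G_L}$ is a sum of two de Rham characters for some finite extension $L/K$. Their Frobenius eigenvalues lie in $\Omega_0$, so they belong to a countable set. Since $V$ embeds in $\Ind_{G_L}^{G_K}(V|_{G_L})$, there are countably many such $V$.

It remains to give the examples. Take an irreducible two dimensional representation of $G_K$ with finite image, and twist it by the unramified character of the Weil group with Frobenius eigenvalue $q^{w/2}$. Every choice of lines $F^w_\sigma$ is weakly admissible. This gives pairwise non-isomorphic representations, parametrized by $\mathbb P^1(\Omega)^{d_K}$.

For crystalline examples, take the unramified Weil representation with eigenvalues $\pm q^{w/2}$, and lines $F^w_\sigma$ different from both eigenlines. Both eigenlines then satisfy \eqref{wa} strictly, so the resulting representations are irreducible. They are parametrized by $(\Omega^\times)^{d_K}/\Omega^\times$, which is uncountable when $K\neq\Qp$.
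\end{proof}

\end{document}
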